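# A Fredholm Determinant for the Leading Particles of the XXZ Domain Wall

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tracy and Widom used a Cauchy determinant to sum the Bethe Ansatz series for the $m$th particle in ASEP. We apply this idea to the XXZ quantum spin chain started from a domain wall, where Saenz, Tracy and Widom posed the problem of finding the limit law of the left-most up spin. For every anisotropy $\Delta\ne0$ we prove that the positions of the leading particles, divided by the time, converge jointly in distribution. The limit is described by a determinantal process of magnons and their bound states, and the distribution function of the $m$th particle is a contour integral of a Fredholm determinant. Earlier work obtained the limit on an outer range of velocities, where only single magnons contribute.

## I. Introduction

The spin-1/2 XXZ chain is the standard example of an interacting quantum system solvable by Bethe Ansatz. We call an up spin a particle and a down spin a hole. A configuration is a set $X\subset\mathbb Z$ containing all large positive integers and no large negative ones. The vectors $|X\rangle$ form an orthonormal basis of a Hilbert space $\mathcal H$, and the Hamiltonian is
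$$H|X\rangle=\sum_{X'}\big(|X'\rangle-\Delta|X\rangle\big),$$
where $X'$ runs over the configurations obtained from $X$ by moving one particle to an adjacent hole. Since $\|H^k|X\rangle\|\le C_X^k\,k!$, this is essentially self-adjoint on the span of the basis.

Our initial state is the domain wall $\Omega=|\mathbb Z^+\rangle$. At time $t$ the configuration $X$ has probability $|\langle X|e^{-itH}\Omega\rangle|^2$, and we write $x_1(t)<x_2(t)<\cdots$ for its elements. Conjugation by the sign $(-1)^{\sum(j-x_j)}$ takes the real operator $H_\Delta$ to $-H_{-\Delta}$, so the probabilities are even in $\Delta$.

When $\Delta=0$ the particles are free fermions, and $x_1(t)$ has Tracy–Widom fluctuations of order $t^{1/3}$ about $-2t$ [4, 13]. For $\Delta\ne0$ there were competing predictions. Hydrodynamics puts the edge of the bulk at $-2t\sqrt{1-\Delta^2}$ when $|\Delta|<1$ [3]. Bulchandani and Karrasch [1] argued for Tracy–Widom statistics at $-2t$, while Stéphan [15] anticipated that the first particle is spread over a region of order $t$. Saenz, Tracy and Widom [13] found exact multiple integrals for the law of $x_1(t)$ (see also [16]). They expected fluctuations of order $t^{1/3}$ about $-2t$ and left the limit law open. (For a related result in the folded chain see [5].)

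The closest work to ours is the recent paper of Krajnik [11], which also treats partially filled initial states. He removes extreme particles by operators with one-particle dynamics, and evaluates their correlations as Izergin–Korepin determinants. For the domain wall he finds that the $t^{1/3}$ window is asymptotically empty. He also derives a Fredholm determinant for the number of particles beyond $-vt$, when $v$ lies in an outer interval. Its kernel acts on the momenta of single magnons. At $\Delta=1$ his explicit range is $v>3/(4\log2)$ in our units, and by (3) below this carries less than one eighth of the limit law of $x_1(t)/t$.

Here we find the whole limit law, jointly for all the $x_m(t)/t$ and for every $\Delta\ne0$. When $|\Delta|>1/\sqrt2$ bound states enter, infinitely many kinds of them when $|\Delta|\ge1$, and the single-magnon determinant fails at the velocities they reach.

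The determinant arises as it does in Tracy and Widom's work on ASEP [17]: the two-body factors in the $k$th term of a series form a Cauchy determinant. The difficulty is that the bound states must be extracted from a state with infinitely many particles, for which we have no spectral decomposition. We do this with a norm inequality that is uniform in the number of particles (Lemma 1) and a telescoping identity, also obtained from the Cauchy determinant (Lemma 3).

## II. Determinant Representation

We may assume $\Delta>0$. Define a function $s$ and a number $\gamma>0$ by
$$\begin{array}{lll}s(u)=\sinh u,&\Delta=\cos\gamma,\ \ \gamma<\pi/2,&\text{if }\Delta<1,\\ s(u)=u,&\gamma=1,&\text{if }\Delta=1,\\ s(u)=\sin u,&\Delta=\cosh\gamma,&\text{if }\Delta>1.\end{array}$$
Set $\eta=i\gamma$, $\sigma_n=s(n\eta)/i$ and $\sigma=\sigma_1$. Let $v_0=2\sqrt{1-\Delta^2}$ if $\Delta<1$, and $v_0=0$ otherwise.

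Call a positive integer $n$ *admissible* if $\Delta\ge1$ or $n\gamma<\pi/2$. Let $\Lambda$ be the set of points $z=\lambda+n\eta/2$ with $\lambda$ real and $n=n(z)$ admissible, where $|\lambda|\le\pi/2$ if $\Delta>1$. We give it the measure $dz=d\lambda$. Such a point represents a bound state of $n$ magnons, with velocity
$$V(z)=\frac{\sigma\,s(2\,\mathrm{Re}\,z)}{|s(z)|^2}.$$
On the $n$th line the critical values of $V$ are its extrema $\pm2\sigma/\sigma_n$, and they are nondegenerate. For $v>v_0$ the set $\Lambda_v=\{z\in\Lambda:V(z)\le-v\}$ is compact. Our kernel is
$$K(z,z')=-\frac{\sigma}{2\pi\,s(z-\bar z')\,s(z-\bar z'+\eta)},$$
and the determinants below are taken on $L^2(\Lambda_v)$.

**Theorem.** *Let $v>v_0$, and let $g:\mathbb R\to[0,1]$ be continuous and equal to one on $[-v,\infty)$. Then*
$$\lim_{t\to\infty}\mathbb E\prod_j g\big(x_j(t)/t\big)=\det\big(I-K\,(1-g(V)^n)\big).\tag{1}$$
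*The variables $x_1(t)/t,\ x_2(t)/t,\dots$ converge jointly in distribution. To obtain the limit, take the determinantal process on $\Lambda$ with kernel $K$. For each of its points with $V(z)<-v_0$, write down $V(z)$ exactly $n(z)$ times. Arrange these numbers in increasing order and, if $\Delta>1$, follow them by zeros. In particular,*
$$\lim_{t\to\infty}\mathbb P\big(x_m(t)\le-vt\big)=\frac1{2\pi i}\oint_{|\zeta|=2}\frac{\det\big(I-K\,(1-\zeta^n)\big)}{\zeta^m\,(\zeta-1)}\,d\zeta,\tag{2}$$
$$\lim_{t\to\infty}\mathbb P\big(x_1(t)>-vt\big)=\det(I-K).\tag{3}$$

Sections III–VI prove (1). Let us see now that the rest follows from it. We have
$$K(z,z')=\frac1{2\pi}\int e^{i\omega(z-\bar z')}\,(1-e^{-\gamma\omega})\,d\nu(\omega).$$
Here $\nu$ is $d\omega/(1-e^{-\pi\omega})$ on $\mathbb R$ if $\Delta<1$, is $d\omega$ on $\mathbb R^+$ if $\Delta=1$, and has mass two at each of $2,4,6,\dots$ if $\Delta>1$. So the Fourier transform in $\lambda$ turns $K$ into multiplication by a matrix of rank at most one. On the support of $\nu$ its eigenvalue is
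$$\frac{e^{-\gamma\omega}-e^{-(M+1)\gamma\omega}}{1-e^{-\pi\omega}}\quad(\Delta<1),\qquad e^{-\gamma\omega}\quad(\Delta\ge1),$$
where $M$ is the largest admissible integer. Hence $0\le K\le I$, and the determinantal process exists [14].

Formula (1) is the convergence of Laplace functionals on $[-\infty,-v_0)$. The limit has no fixed atoms there, so the numbers of particles to the left of finitely many rays $-vt$ converge jointly. This gives (2) and (3).

The number of points of the process in a set is a.s. finite or a.s. infinite according as the trace of $K$ on that set is finite or infinite [14]. If $\Delta\le1$ the set $\{V<-v_0\}$ contains a half-line, on which $K(z,z)$ is a positive constant. So the list in the theorem is infinite and determines the limit of every $x_m(t)/t$. If $\Delta>1$ the list is finite, and the remaining limits are zero because $x_m(t)\le m$.

**Remark 1.** The block $n=n'=1$ of $K$ corresponds to the kernel of [11], and it is all of $K$ when $\Delta\le1/\sqrt2$. For larger $\Delta$, bound pairs appear as soon as $v<1/\Delta$.

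**Remark 2.** When $\Delta>1$ the nonzero eigenvalues of $K$ on all of $\Lambda$ are $\tau,\tau^2,\dots$, with $\tau=e^{-2\gamma}$. This may be compared with the Mehler kernel in [17]. When $\Delta=1$ there is a simple check. The bound state $z$ has energy $-n/|z|^2$, and $K(z,z)=1/(2\pi n(n+1))$. The mean total energy of the process is therefore $-1$, which is $\langle\Omega,H\Omega\rangle$.

## III. Transfer Matrices

Let $\mathcal H_y$ be the closed span of the $|X\rangle$ with $X\subset(y,\infty)$. Let $\Pi_y$ be the projection onto it, and let $\Omega_y=|\{y+1,y+2,\dots\}\rangle$. For a configuration in $\mathcal H_y$, "holes" means the finitely many holes to the right of $y$. Inner products are linear in the second argument.

A *line of capacity $m$* is an auxiliary space $\mathbb C^{m+1}$, whose basis vector $|j\rangle$ records that the line carries $j$ particles. We always take $m$ admissible. (For $m=0$ the operators below are the identity.) A line meets a site through the matrix $L(u)$ on $\mathbb C^{m+1}\otimes\mathbb C^2$ that fixes $|0,0\rangle$ and $|m,1\rangle$, and acts on the span of $|j,1\rangle,\,|j+1,0\rangle$ by
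$$\frac1{s(u+\frac{m+1}2\eta)}\begin{pmatrix}s\big(u+(j-\frac{m-1}2)\eta\big)&i\sqrt{\sigma_{j+1}\sigma_{m-j}}\\ i\sqrt{\sigma_{j+1}\sigma_{m-j}}&s\big(u-(j-\frac{m-1}2)\eta\big)\end{pmatrix}.\tag{4}$$
It is symmetric, and it is unitary for real $u$. For $m=1$ it is the six-vertex matrix, with weights $w(u)=s(u)/s(u+\eta)$ and $c(u)=s(\eta)/s(u+\eta)$.

Define $T_j^{(m)}(u)$ on $\mathcal H_y$ by letting the line enter with $j$ particles, meet the sites $y+1,y+2,\dots$ in turn, and end up full. The last hole cannot move to the left, so each row of this matrix has finitely many nonzero entries. The operators therefore act on formal linear combinations of configurations, meromorphically in $u$. The operator $T^{(m)}=T_0^{(m)}$ does not depend on $y$. We write $B=T^{(1)}$ and $D=T_1^{(1)}$.

We use three standard facts.

**(a)** The $B(u)$ commute, and so do the $D(u)$ [10]. By fusion [9, 12], with $u_k=u+(k-\frac{m+1}2)\eta$,
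$$T^{(m)}(u)=B(u_1)\cdots B(u_m),\qquad T_m^{(m)}(u)=D(u_1)\cdots D(u_m).\tag{5}$$

**(b)** For arbitrary $u_j$, the coefficient in $B(u_1)\cdots B(u_r)\Omega_y$ of the configuration with holes at $y+h_1<\dots<y+h_r$ is Bethe's wave function [10]
$$\prod_jc(u_j)\sum_{\pi\in S_r}\ \prod_{j<l}\frac{1-2\Delta w_{\pi(j)}+w_{\pi(j)}w_{\pi(l)}}{w_{\pi(l)}-w_{\pi(j)}}\ \prod_jw_{\pi(j)}^{h_j-1},\qquad w_j=w(u_j).\tag{6}$$

**(c)** For two lines of capacity $m$ there is a matrix $R(u)$ that conserves particles, fixes $|m,m\rangle$, and satisfies
$$R(u-u')\,L_1(u)\,L_2(u')=L_2(u')\,L_1(u)\,R(u-u').\tag{7}$$
It is unique for generic parameters [8, 12]. Let $\check R$ be $R$ followed by the interchange of the two lines. Apart from invertible diagonal factors on the two sides, which are entire in $u$ and equal to $I$ at $u=0$,
$$\check R(u)=\sum_{J=0}^m\ \prod_{k=J+1}^m\frac{s(k\eta-u)}{s(k\eta+u)}\;\pi_J.\tag{8}$$
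The $\pi_J$ are the complementary idempotents of the $U_q(sl_2)$ Clebsch–Gordan decomposition. When $\Delta<1$ they are regular for $2m\gamma<\pi$, so (7) and (8) hold for all admissible $m$.

Next we need some bounds. Let $U_m$ be the region $\mathrm{Im}\,u>-\gamma/2$, with the added condition $\mathrm{Im}\,u<(\pi-m\gamma)/2$ if $\Delta<1$. From $|s(x+ih)|^2=s(x)^2+|s(ih)|^2$ we see that the upper left entries $\alpha_j$ of (4) have modulus less than one in $U_m$.

Fix the number of holes. An entry of $T_j^{(m)}(u)$ is a product of boundedly many factors from the holes, and of one $\alpha_l$ for every other site that the line passes while not full. The stretches on which the line is not full begin at old holes or at $y$, and they end at new holes. So the absolute row and column sums are bounded, and by Schur's test $T_j^{(m)}(u)$ is bounded and analytic in $U_m$. This bound depends on the number of holes. For real $u$ the $T_j^{(m)}(u)$ are isometries with orthogonal ranges, and $T^{(m)}(u)$ extends to an isometry of $\mathcal H$.

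By a *Bethe vector* we mean a product of operators $T^{(m_j)}(u_j)$, with $u_j\in U_{m_j}$, applied to some $\Omega_{y_0}$. It decays exponentially in the position of the last hole. If $\varphi$ is a Bethe vector then
$$\|T^{(m)}(u)\varphi\|=O(d^{-1/2})\quad\text{as}\quad d=\mathrm{Im}\,u+\gamma/2\downarrow0,\tag{9}$$
locally uniformly in the other parameters. Indeed, only $|\alpha_0|$ tends to one, and $1-|\alpha_0|^2$ is of order $d$. Up to the last hole of a configuration the line has polynomially many histories, each of bounded weight. Beyond that hole the squared norm is a product of geometric series, at most one of which has ratio $|\alpha_0|^2$.

For $m=1$ the matrix $L(0)$ exchanges the line and the site, so $B(0)$ is the right shift $S$. Since $w'(0)=1/(i\sigma)$ and $c'(0)=-\Delta/(i\sigma)$, we have $S^{-1}B'(0)=-iH/\sigma$ on the basis vectors. Chernoff's product formula [2] then gives
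$$\mathcal U_N:=\big(S^{-1}B(\sigma t/N)\big)^N\to e^{-itH}\quad\text{strongly}.\tag{10}$$

Now let $\mathcal M_1,\mathcal M_2$ be the products of the $L$'s of two lines over the sites $y+1,\dots,y'$. By (7),
$$\mathcal M_2(u')^{-1}R(u-u')\,\mathcal M_1(u)=\mathcal M_1(u)\,R(u-u')\,\mathcal M_2(u')^{-1},$$
and $\mathcal M_2(u')^{-1}=\mathcal M_2(\bar u')^*$. Take the entry between $\langle m,j|$ and $|i,m\rangle$ and between two configurations, and let $y'\to\infty$. If $|\mathrm{Im}\,u|,|\mathrm{Im}\,u'|<\gamma/2$, the terms on the left in which the lines do not end full tend to zero. Omitting the superscript $m$, we obtain
$$T_j(\bar u')^*\,T_i(u)=\sum_{k,l}\langle k,j|R(u-u')|i,l\rangle\;T_k(u)\,T_l(\bar u')^*.\tag{11}$$

This relation gives bounds that do not depend on the number of holes. (At $\Delta=1$ their strip of validity is the one in which the charges of [6] are quasilocal.)

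**Lemma 1.** *Let $|\mathrm{Im}\,u|<\gamma/2$ and $y\ge y_0$, and let $\zeta\in\mathcal H_{y_0}$ have a definite number of holes. Then*
$$\|T_m^{(m)}(u)\,\Pi_y\zeta\|\le\kappa\,\|T^{(m)}(u)\zeta\|,\qquad\|T^{(m)}(u)^*\zeta\|\le\kappa'\,\|T^{(m)}(u)\zeta\|,$$
*where $T_m^{(m)}$ acts on $\mathcal H_y$ and the adjoint is taken in $\mathcal H_{y_0}$. For given $\Delta$ and $m$, the constants are continuous functions of $\mathrm{Im}\,u$ alone. As $d=\mathrm{Im}\,u+\gamma/2\downarrow0$ we have $\kappa=O(d^{-1/2})$ and $\kappa'=O(1)$.*

*Proof.* By (11), for any vectors $\zeta_0,\dots,\zeta_m$ with boundedly many holes,
$$\Big\|\sum_jT_j(u)\zeta_j\Big\|^2=\big\langle Y,\check R(u-\bar u)Y\big\rangle,\qquad Y=\sum_{j,l}|j,l\rangle\otimes T_l(u)^*\zeta_j.$$
Taking adjoints in (7), and using uniqueness and continuity, we see that $\check R$ is Hermitian on the imaginary axis. By (8), $\check R(u-\bar u)$ is finite and invertible in our strip, and it equals $I$ for real $u$. So it is positive definite throughout the strip. If $\rho_-$ and $\rho_+$ are its least and greatest eigenvalues, then
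$$\rho_-\sum_{j,l}\|T_l^*\zeta_j\|^2\le\Big\|\sum_jT_j\zeta_j\Big\|^2\le\rho_+\sum_{j,l}\|T_l^*\zeta_j\|^2.\tag{12}$$
Again by (8), $\rho_+=O(d^{-1})$ and $\rho_-^{-1}=O(1)$ as $d\downarrow0$.

The second inequality of the lemma follows from the lower bound in (12), used on $\mathcal H_{y_0}$ with only $\zeta_0=\zeta$ nonzero.

For the first, sort the terms of $\Pi_yT^{(m)}(u)\zeta$ by the number $j$ of particles the line carries after site $y$. This writes it as $\sum_jT_j\zeta_j$ on $\mathcal H_y$. No particle is left behind at or before $y$, so $j=0$ occurs only if there was none there to begin with. Thus $\zeta_0=\Pi_y\zeta$, and (12) gives
$$\|T_m\zeta_0\|^2\le\rho_+\sum_l\|T_l^*\zeta_0\|^2\le\frac{\rho_+}{\rho_-}\,\|\Pi_yT^{(m)}(u)\zeta\|^2.\qquad\square$$

The derivation of (11) applies equally to two bundles of lines of capacity one, with $R$ a square array of six-vertex matrices. Taking the expectation in $\Omega_y$ leaves a single entry of $R$, the partition function with domain wall boundary conditions. By Izergin's formula [7],
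$$\Big\langle\prod_jB(\bar b_j)\Omega_y,\ \prod_jB(a_j)\Omega_y\Big\rangle=Z(a|b):=\frac{\det\Big(\dfrac{s(\eta)}{s(a_j-b_l)\,s(a_j-b_l+\eta)}\Big)}{\det\Big(\dfrac1{s(a_j-b_l)}\Big)}.\tag{13}$$
There is a nonempty open subset of $U_m$ on which all the $u_k$ in (5) lie in $U_1$. So by analytic continuation (13) holds for all Bethe vectors.

For $\mathbf z=(z_1,\dots,z_k)$ with $z_j=\lambda_j+n_j\eta/2\in\Lambda$, set
$$\Omega_{\mathbf z}=\prod_jT^{(n_j-1)}(\lambda_j)\,B(z_j)\;\Omega,\qquad\psi_{\mathbf z}=e^{-itH}\Omega_{\mathbf z}.$$
We shall see that $\psi_{\mathbf z}$ is what remains after the bound states $z_1,\dots,z_k$ are removed, and that their removal produces the factor
$$C(\mathbf z)=\prod_j\frac1{2\pi\sigma_{n_j}}\ \prod_{j<l}\left|\frac{s(z_j-z_l)}{s(z_j-\bar z_l)}\right|^2.$$
This is where the idea of [17] enters. The product is a Cauchy determinant,
$$C(\mathbf z)=\det\Big(\frac{i}{2\pi\,s(z_j-\bar z_l)}\Big).$$
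The $T^{(n_j-1)}(\lambda_j)$ are isometries, so $\|\Omega_{\mathbf z}\|^2=Z(\mathbf z|\bar{\mathbf z})$. The Cauchy determinant cancels the denominator of (13), and
$$C(\mathbf z)\,\|\psi_{\mathbf z}\|^2=\det\big(K(z_j,z_l)\big)=:\rho(\mathbf z).\tag{14}$$

## IV. Removing the Left-most Particle

Define $E_y:\mathcal H\to\mathcal H_y$ by $E_y|X\rangle=|X\setminus\{y\}\rangle$ if $\min X=y$, and $E_y|X\rangle=0$ otherwise. In this section $\varphi=\prod_jB(a_j)\,\Omega_{y_0}$ is a Bethe vector, written out by means of (5). We assume $k=y-y_0>0$ and set
$$Q(\mu)=s(\mu)^{-k}\prod_js(\mu-a_j).$$
By continuity we may take the parameters of $\varphi$ to be generic in the proofs. The next lemma is a counterpart, for Bethe vectors, of the removal formula in [11].

**Lemma 2.** *With the integral taken over a small circle about zero,*
$$E_y\varphi=\frac1{2\pi i}\oint\frac{Q(\mu)\ \Pi_yB(\mu)\varphi}{Q(\mu-\eta)\,s(\mu-\eta)}\,d\mu.$$

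*Proof.* Give the sites $y_0+1,\dots,y$ small distinct parameters $\theta_1,\dots,\theta_k$, so that a line with parameter $u$ meets the $l$th of them through $L(u-\theta_l)$. The $B$'s still commute.

We read the array of vertices by columns. An initially occupied site acts on the lines $a_j$ by an operator $\mathbf B(\theta)$ if it ends empty, and by $\mathbf D(\theta)$ if it ends occupied. Let $\mathbf F$ take the state of the lines after site $y$ to the resulting vector on $(y,\infty)$. Then
$$E_y\varphi=\mathbf F\,\mathbf D(\theta_k)\,\mathbf B(\theta_{k-1})\cdots\mathbf B(\theta_1)|0\rangle.$$
We have $\mathbf D(\theta)|0\rangle=\prod_jw(a_j-\theta)\,|0\rangle$. By the Yang–Baxter equation the $\mathbf B$'s commute, and
$$\mathbf D(\theta)\mathbf B(\theta')=\frac{s(\theta-\theta'-\eta)}{s(\theta-\theta')}\,\mathbf B(\theta')\mathbf D(\theta)+\frac{s(\eta)}{s(\theta-\theta')}\,\mathbf B(\theta)\mathbf D(\theta').$$
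Moving $\mathbf D$ to the right in the usual way [10] gives
$$E_y\varphi=\sum_{r=1}^k\ \operatorname*{Res}_{\mu=\theta_r}\left[\prod_jw(a_j-\mu)\ \frac{\prod_{l<k}s(\mu-\theta_l-\eta)}{\prod_{l\le k}s(\mu-\theta_l)}\right]\ \mathbf F\prod_{l\ne r}\mathbf B(\theta_l)|0\rangle.$$

The last vector equals $\Pi_yB(\theta_r)\varphi$. To see this, note that $\Pi_yB(\mu)\varphi$ is symmetric in the $\theta$'s, again because the column operators commute. So we may take $r=1$. Let the line with parameter $\theta_1$ act first. It takes the particle from the first site and remains full, after which the other lines pass that site with weight one. This leaves $\mathbf F\prod_{l\ne1}\mathbf B(\theta_l)|0\rangle$.

The sum is therefore a contour integral. Letting all $\theta_l\to0$ gives the lemma. $\square$

We shall have to enlarge the contour below the line $\mathrm{Im}\,\mu=-\gamma/2$, where $B(\mu)\varphi$ ceases to lie in $\mathcal H$. The next lemma shows what must be added to repair this. Define the formal vectors
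$$A_n(\mu)=Q(\mu+(n-1)\eta)\ D(\mu)D(\mu+\eta)\cdots D(\mu+(n-2)\eta)\ \Pi_yB(\mu+(n-1)\eta)\varphi.$$
Thus $A_1$ is the numerator in Lemma 2.

**Lemma 3.** *Let $n$ be admissible. The coordinates of $A_1+\dots+A_n$ have poles only where $s(\mu)\,s(\mu+n\eta)=0$. For $-n\gamma/2<\mathrm{Im}\,\mu<-(n-1)\gamma/2$,*
$$A_1(\mu)+\dots+A_n(\mu)=Q(\mu)\ \Pi_y\,T^{(n-1)}\big(\bar\mu-\tfrac n2\eta\big)^*\ T^{(n)}\big(\mu+\tfrac{n-1}2\eta\big)\varphi.\tag{15}$$

*Proof.* Let $e(u)$ be $e^u$, $1$ or $e^{iu}$ according as $\Delta<1$, $\Delta=1$ or $\Delta>1$. Then
$$\frac{s(\eta)}{s(u)\,s(u+\eta)}=\frac{e(u)}{s(u)}-\frac{e(u+\eta)}{s(u+\eta)}.$$
Expand the numerator of (13) by rows and evaluate each resulting Cauchy determinant. This gives the known expansion (compare [18]) $Z(a|b)=\sum_I\omega_I$, where $I$ runs over the subsets of the indices of $a$ and
$$\omega_I=e\Big(\sum a_j-\sum b_l\Big)\,(-e(\eta))^{|I|}\prod_{j\in I,\ l\notin I}\frac{s(a_j-a_l+\eta)}{s(a_j-a_l)}\ \prod_{j\in I}\prod_l\frac{s(a_j-b_l)}{s(a_j-b_l+\eta)}.$$

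All the vectors in (15) have the same number $r$ of holes, and there is nothing to prove if $r<0$. We pair them with $\chi=B(\bar b_1)\cdots B(\bar b_r)\Omega_y$, where the $b_l$ are small. Since $\Omega_y=B(0)^k\Omega_{y_0}$, we let $b$ be the list $b_1,\dots,b_r$ followed by $k$ zeros. It has one more entry than $a$. With $\omega_I$ formed from these two lists, set
$$\tilde Q(\mu)=\prod_{l\le r}s(\mu-b_l),\qquad P=Q/\tilde Q,\qquad\Phi(\mu)=e(\mu)\,P(\mu)\sum_I\omega_I\prod_{j\in I}\frac{s(a_j-\mu+\eta)}{s(a_j-\mu)}.$$

Append $\mu,\mu+\eta,\dots,\mu+(n-1)\eta$ to $a$, and append $\mu+\varepsilon+\eta,\dots,\mu+\varepsilon+(n-1)\eta$ to $b$. Let $Z_n(\mu)$ be the limit of the resulting $Z$ as $\varepsilon\to0$. We claim that
$$P(\mu)\,Z_n(\mu)=\Phi(\mu)-\Phi(\mu+n\eta).\tag{16}$$
In the expansion of $Z$, a subset contributes zero unless its new elements form a final segment $\{\mu+j\eta:j_0\le j<n\}$. The factors linking such a segment with the new $b$'s multiply to
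$$\prod_{j=j_0}^{n-1}\frac{s((j-n+1)\eta-\varepsilon)}{s(j\eta-\varepsilon)}.$$
This tends to zero if $0<j_0<n$, and to $(-1)^{n-1}$ if $j_0=0$. So only the empty segment and the whole segment survive. For a given set $I$ of old indices the other products telescope. The two segments contribute $e(\mu)\,\omega_I$ times, respectively,
$$\prod_{j\in I}\frac{s(a_j-\mu+\eta)}{s(a_j-\mu)}\qquad\text{and}\qquad-e(n\eta)\,\frac{P(\mu+n\eta)}{P(\mu)}\prod_{j\in I}\frac{s(a_j-\mu-(n-1)\eta)}{s(a_j-\mu-n\eta)}.$$
This proves (16). By (13), the pairing of $\chi$ with the right side of (15) is therefore
$$Q(\mu)Z_n(\mu)=\tilde Q(\mu)\,\big(\Phi(\mu)-\Phi(\mu+n\eta)\big).\tag{17}$$

For the left side we use a case of (11), namely $B(\bar b_l)^*D(\mu)=w(\mu-b_l)\,D(\mu)B(\bar b_l)^*$. It shows that $\langle\chi,\cdot\,\rangle$ is a left eigenvector of $D(\mu)$ with eigenvalue $\tilde Q(\mu)/\tilde Q(\mu+\eta)$. Together with the case $n=1$ of (16), this gives
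$$\langle\chi,A_j(\mu)\rangle=\tilde Q(\mu)\,\big(\Phi(\mu+(j-1)\eta)-\Phi(\mu+j\eta)\big)\tag{18}$$
when $\mu,\dots,\mu+(j-1)\eta$ lie in $U_1$. The sum of (18) over $j\le n$ is (17).

It remains to pass from pairings to coordinates. The term of lowest order in (6) at $u=0$ is a Schur polynomial, a different one for each configuration. Hence the Taylor coefficients of $\chi$ at $b=0$ are finite combinations of configurations, and no nonzero formal vector with $r$ holes is orthogonal to all of them. The Taylor coefficients of (18) are identities between meromorphic functions of $\mu$, so they hold for all $\mu$. This proves (15).

Finally, the poles of $\Phi$ at the $a_j$ are cancelled by $P$. So its Taylor coefficients in $b$ have poles only where $s(\mu)=0$, and the assertion about poles follows from (17). $\square$

## V. Expansion in Bound States

Fix $v>v'>v_0$. If $\Delta<1$ let $M$ be the largest admissible integer, and otherwise choose $M$ with $2\sigma/\sigma_M<v'$. If $\Delta\le1$ choose $\lambda_0$ so that $|V(\mu)|\le v'$ for all complex $\mu$ with $|\mathrm{Re}\,\mu|\ge\lambda_0$. If $\Delta>1$ take $\lambda_0=\pi/2$, so that $V=0$ on $\mathrm{Re}\,\mu=\pm\lambda_0$. All points of $\Lambda_v$ then have $n\le M$ and $|\lambda|<\lambda_0$.

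Fix also $\mathbf z=(z_1,\dots,z_k)$ with all $z_j\in\Lambda_v$. Constants may depend on these data, but not on $t$, $y$ or $N$. Set
$$q(\mu)=\prod_j\prod_{l=0}^{n_j-1}s(\mu-z_j+l\eta),\qquad e^{ip_n(\lambda)}=\frac{s(\lambda-n\eta/2)}{s(\lambda+n\eta/2)}.$$
For real $\lambda$ and $z=\lambda+n\eta/2$ we compute that $p_n'=\sigma_n/|s(z)|^2$ and $V(z)=-\sigma p_n''/p_n'$. Define
$$W_y(z)=T_{n-1}^{(n-1)}(\lambda)\ \Pi_y\,e^{-itH}B(z)\,\Omega_{\mathbf z}.$$

**Lemma 4.** *For $n\le M$ the vector $W_y(\lambda+n\eta/2)$ is analytic in $\lambda$ on a fixed neighborhood of $[-\lambda_0,\lambda_0]$, and it is bounded there uniformly in $y$ and $t$. For $t\ge1$ and $y\le-vt$,*
$$E_y\psi_{\mathbf z}=-\frac1{2\pi i}\sum_{n=1}^M\int_{-\lambda_0}^{\lambda_0}e^{i(yp_n+\sigma tp_n')}\ \frac{q(\lambda+n\eta/2)}{q(\lambda-n\eta/2)}\ \frac{W_y(\lambda+n\eta/2)}{s(\lambda-n\eta/2)}\,d\lambda+O(|y|^{-1}),\tag{19}$$
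*with the error measured in norm.*

*Proof.* We apply Section IV to $\varphi=\mathcal U_N\Omega_{\mathbf z}$, with $y_0=-N<y$. Then
$$Q(\mu)=q(\mu)\,s(\mu)^{-y}\Big(\frac{s(\mu-\sigma t/N)}{s(\mu)}\Big)^N.$$
As $N\to\infty$ this tends to $q\,Q_0$, where $Q_0(\mu)=s(\mu)^{-y}e^{-\sigma t\,s'(\mu)/s(\mu)}$. Put
$$J_n(\mu)=\frac{A_n(\mu)}{Q(\mu-\eta)\,s(\mu-\eta)}.$$
In terms of $\lambda=\mu+(n/2-1)\eta$ we have, by (5),
$$J_n=\frac{Q(\lambda+n\eta/2)}{Q(\lambda-n\eta/2)}\ \frac{T_{n-1}^{(n-1)}(\lambda)\,\Pi_yB(\lambda+n\eta/2)\varphi}{s(\lambda-n\eta/2)}.\tag{20}$$

*The contours.* For $0\le n\le M$ let $\Gamma_n$ be the rectangle
$$|\mathrm{Re}\,\mu|\le\lambda_0,\qquad-n\gamma/2\le\mathrm{Im}\,\mu\le-(n-1)\gamma/2,$$
except that the bottom of $\Gamma_M$ is raised by a small amount, fixed below.

After cancellation, the poles of $q(\lambda+n\eta/2)/q(\lambda-n\eta/2)$ are at $\lambda=z_j+(n/2-l)\eta$ with $l<\min(n,n_j)$, and these have $\mathrm{Im}\,\lambda\ge\gamma$. The other poles of $J_n$ are at $\mu=-(n-1)\eta$, at $\mu=-n\eta$, or on the line $\mathrm{Im}\,\mu=\gamma$. When $\Delta<1$, their translates by nonzero multiples of $i\pi$ miss the rectangles because $(M+1)\gamma<\pi$.

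It follows that the only pole of $J_1$ in $\Gamma_0\cup\Gamma_1$ is at zero, and that $J_n$ has none in $\Gamma_{n-1}$ when $n\ge2$. For $n\ge2$ the sum $J_1+\dots+J_n$ could have poles in $\Gamma_n$ only at points $-l\eta$ with $0<l<n$. There $Q(\mu-\eta)\ne0$, since $\mathrm{Re}\,z_j<0$, so Lemma 3 excludes these poles. By Lemma 2 and Cauchy's theorem, applied to each coordinate,
$$2\pi i\,E_y\varphi=\oint_{\partial(\Gamma_0\cup\Gamma_1)}J_1+\sum_{n=2}^M\Big(\oint_{\partial\Gamma_{n-1}}J_n+\oint_{\partial\Gamma_n}(J_1+\dots+J_n)\Big).$$
The integrals of $J_1+\dots+J_{n-1}$ and $J_n$ along the bottom of $\Gamma_{n-1}$ cancel the integral of their sum along the top of $\Gamma_n$. What remains, for $1\le n\le M$, is:

(i) $J_n$ along the top of $\Gamma_{n-1}$, where $\lambda$ is real;

(ii) $J_n$ along the vertical sides of $\Gamma_{n-1}$;

(iii) $J_1+\dots+J_n$ along the vertical sides of $\Gamma_n$ and, for $n=M$, along its bottom.

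*The vector factors.* The isometry $\mathcal U_N$ commutes with the $T^{(m)}$. So by Lemma 1 the vector in the numerator of (20) has norm at most
$$\kappa\,\|T^{(n)}(\lambda+\eta/2)\,\Omega_{\mathbf z}\|.$$
This is bounded near the real segment. On (ii) it is $O(d^{-1/2})$, where $d$ now denotes the distance from $\mu$ to the lines $\mathrm{Im}\,\mu\in\frac\gamma2\mathbb Z$, and it is bounded near the upper ends.

By (10) this vector tends to $W_y$ as $N\to\infty$, since its number of holes does not depend on $N$. This proves the first assertion of the lemma, and shows that (i) tends to the main term of (19).

On (iii), Lemmas 3 and 1 give
$$\|A_1+\dots+A_n\|\le\kappa'\,|Q(\mu)|\ \big\|T^{(n-1)}(\bar\mu-\tfrac n2\eta)\,T^{(n)}(\mu+\tfrac{n-1}2\eta)\,\Omega_{\mathbf z}\big\|.$$
The two operators commute. The imaginary parts of their arguments have sum $-\gamma/2$, so only one of them at a time is near the edge of its region. By (9) the last norm is $O(d^{-1/2})$, which is integrable.

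*The scalar factors.* In the limit $N\to\infty$ the remaining factor is a bounded function times $Q_0(\mu_1)/Q_0(\mu_2)$. Here $\mu_{1,2}=\lambda\pm n\eta/2$ on (ii), and $\mu_1=\mu$, $\mu_2=\mu-\eta$ on (iii). With $r_j=|s(\mu_j)|^2$ we have
$$2\log|Q_0(\mu_j)|=|y|\log r_j-tV(\mu_j).$$
Since $\mu_1$ and $\mu_2$ have the same real part, $r_1V(\mu_1)=r_2V(\mu_2)$. Suppose that
$$r_1\le r_2\qquad\text{and}\qquad\tfrac12\big(|V(\mu_1)|+|V(\mu_2)|\big)\le v'.\tag{21}$$
The logarithmic mean is at most the arithmetic mean, so $|V(\mu_1)-V(\mu_2)|\le v'\log(r_2/r_1)$. Since $t\le|y|/v$, we get
$$|Q_0(\mu_1)/Q_0(\mu_2)|\le(r_1/r_2)^{(1-v'/v)|y|/2}.$$
Now $|s(ih_2)|^2-|s(ih_1)|^2=-s(i(h_2+h_1))\,s(i(h_2-h_1))$, and $(M+1)\gamma<\pi$ when $\Delta<1$. Hence there is $c>0$ such that $r_1/r_2\le e^{-c|\mathrm{Im}\,\lambda|}$ on (ii) and $r_1/r_2\le e^{-c}$ on (iii). Granted (21), the contribution of (ii) is $O(|y|^{-1})$ and that of (iii) is exponentially small.

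The second condition in (21) holds on the vertical sides by the choice of $\lambda_0$. For the bottom it suffices to have strict inequality on $\mathrm{Im}\,\mu=-M\gamma/2$, since we may then raise the bottom slightly. If $\Delta\ge1$ this follows from the choice of $M$.

If $\Delta<1$, put $\xi=\cosh(2\,\mathrm{Re}\,\mu)$, $\alpha=\cos M\gamma$ and $\beta=\cos(M+2)\gamma$. From $M\gamma<\pi/2\le(M+1)\gamma$ we get $0<\alpha\le1/\sqrt2$ and $\beta\le-\alpha$. The mean in (21) is then
$$\sigma\sqrt{\xi^2-1}\,\Big(\frac1{\xi-\alpha}+\frac1{\xi-\beta}\Big)\le2\sigma\,\frac{\xi\sqrt{\xi^2-1}}{\xi^2-1/2}\le2\sigma=v_0<v'.\qquad\square$$

## VI. The Scaling Limit

Let $G$ be multiplication by $\prod_{x\in X}g(x/t)$. For $-\infty\le a\le-v$ set
$$F_t(\mathbf z;a)=C(\mathbf z)\,\big\langle\psi_{\mathbf z},\ \Pi_{\lfloor at\rfloor}\,G\,\psi_{\mathbf z}\big\rangle,$$
where $\Pi_{-\infty}=I$. By (14), $0\le F_t(\mathbf z;a)\le\rho(\mathbf z)$. The expectation in (1) is $F_t(\emptyset;-\infty)$. We show that these functions satisfy a closed system of equations in the limit.

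**Lemma 5.** *For $-\infty\le a<b\le-v$, as $t\to\infty$,*
$$F_t(\mathbf z;a)-F_t(\mathbf z;b)=\int_{a<V(z)\le b}g(V(z))^{n(z)}\,F_t(\mathbf z,z;V(z))\,dz+o(1).\tag{22}$$

*Proof.* We may assume $C(\mathbf z)\ne0$. The left side equals
$$C(\mathbf z)\sum_{at<y\le bt}g(y/t)\,\langle E_y\psi_{\mathbf z},\,G\,E_y\psi_{\mathbf z}\rangle.\tag{23}$$
The phase in (19) has derivative $p_n'\,(y-tV)$. By Lemma 4, each derivative of the amplitude is bounded uniformly in $y$ and $t$. So the usual estimates for oscillatory integrals hold in norm.

For $y\le-3t$ an integration by parts gives $\|E_y\psi_{\mathbf z}\|=O(|y|^{-1})$, and these $y$ contribute $o(1)$. For the other $y$, let $\delta$ be the distance from $y/t$ to the critical values of $V$. These are nondegenerate, so van der Corput's estimates give
$$\|E_y\psi_{\mathbf z}\|^2=O\big(t^{-1}(\delta+t^{-2/3})^{-1/2}\big).$$
The $y$ with $\delta<\varepsilon$ therefore contribute $O(\varepsilon^{1/2})+o(1)$, and so does the corresponding part of the integral in (22). Thus we may assume that $[a,b]$ is bounded and contains no critical value.

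On $[a,b]$ the equation $V(z)=y/t$ has finitely many smooth solutions $z^l=\lambda^l+n^l\eta/2$. Stationary phase gives
$$E_y\psi_{\mathbf z}=t^{-1/2}\sum_lc_l(y/t)\,e^{it\Theta_l(y/t)}\,W_y(z^l)+O(t^{-1}),\tag{24}$$
where $\Theta_l'=p_{n^l}(\lambda^l)$ and $c_l$ is continuous. With $z=z^l$ and $n=n^l$,
$$|c_l|^2=\frac1{2\pi\sigma_n\,|V'(z)|}\ \Big|\frac{q(z)}{q(\bar z)}\Big|^2=\frac{C(\mathbf z,z)}{C(\mathbf z)\,|V'(z)|}.\tag{25}$$
For the last equality, note that the zeros $z_j-\eta,\dots,z_j-(n_j-1)\eta$ of $q$ are symmetric about the real axis. So only the zeros $z_j$ affect the modulus.

Divide $[a,b]$ into short intervals. On each, replace $c_l$, $g(y/t)$ and the argument of $W_y$ by constants. By Lemma 4 the resulting error in (23) tends to zero with the mesh, uniformly in $t$.

We now identify $W_y(z)$ for a fixed $z=\lambda+n\eta/2$. Write $T_j=T_j^{(n-1)}(\lambda)$ and $\zeta=e^{-itH}B(z)\Omega_{\mathbf z}$. Then $W_y=T_{n-1}\Pi_y\zeta$, and $T_0\zeta=\psi_{\mathbf z,z}$ by (10).

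When a nonempty line passes an empty site, it drops a particle with probability bounded below. Let $\varepsilon_\ell^2$ be the largest probability that a line is still nonempty after $\ell$ empty sites, so that $\varepsilon_\ell\to0$ as $\ell\to\infty$. Let $\beta_z$ be the vector left on the empty sites $y+1,\dots,y+\ell$ by a line that enters full and leaves empty. It has exactly $n-1$ particles, and $1-\varepsilon_\ell^2\le\|\beta_z\|^2\le1$. With $\delta_y=\|(\Pi_y-\Pi_{y+\ell})\zeta\|$, unitarity gives
$$\|W_y-\beta_z\otimes T_0\Pi_{y+\ell}\zeta\|\le\delta_y+\varepsilon_\ell\|\zeta\|.$$

Next, $\|\Pi_{y+\ell}T_0(I-\Pi_y)\|\le\varepsilon_\ell$. Indeed, in this operator the line is nonempty after site $y$ and leaves the next $\ell$ sites empty. Because (4) is symmetric, that part of the operator is the transpose of the one defining $\varepsilon_\ell$, and the other parts are contractions. Since $T_0$ preserves $\mathcal H_{y+\ell}$, we conclude that
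$$\|W_y(z)-\beta_z\otimes\Pi_{y+\ell}\psi_{\mathbf z,z}\|\le2\delta_y+2\varepsilon_\ell\|\zeta\|.\tag{26}$$
Moreover $\sum_y\delta_y^2\le\ell\|\zeta\|^2$. So replacing $W_y$ in (24) by the product vector in (26) changes (23) by $O(\varepsilon_\ell)+o(1)$.

After this replacement the cross terms with $n^l\ne n^{l'}$ vanish, since the two vectors have different numbers of particles in $(y,y+\ell]$.

Suppose $l\ne l'$ and $n^l=n^{l'}$. The function $p_n=-2\arg s(z)$ is strictly increasing and $\mathrm{Im}\,s(z)>0$, so $\Theta_l'-\Theta_{l'}'$ stays away from $2\pi\mathbb Z$. The partial sums of $e^{it(\Theta_l-\Theta_{l'})(y/t)}$ are therefore bounded. By continuity of $g$, the operator $G$ acts on $\beta_z$ as $g(y/t)^{n-1}+o(1)$, which we also treat as constant on each short interval. The factor that remains is
$$\langle\psi_{\mathbf z,z^{l'}},\ \Pi_{y+\ell}\,G\,\psi_{\mathbf z,z^l}\rangle,$$
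and its total variation in $y$ is at most the product of the two norms. Summation by parts shows that these cross terms are $O(t^{-1})$.

By (25), the diagonal terms add up to
$$\frac1t\sum_y\sum_l\frac{g(y/t)^{n^l}}{|V'(z^l)|}\ F_t\big(\mathbf z,z^l;(y+\ell)/t\big),$$
apart from errors of the kinds already met. The function $F_t(\mathbf z,z;a)$ is bounded, monotone in $a$, and continuous in $z$ uniformly in $a$ and $t$. So this sum approximates the integral in (22). We let $t\to\infty$, then $\ell\to\infty$, and then the mesh tend to zero. $\square$

It remains to solve the system. Define $f_a$ on $\Lambda_v$ to be $1$ where $V\le a$ and $1-g(V)^n$ where $V>a$, and set
$$F(\mathbf z;a)=\sum_{j\ge0}\frac{(-1)^j}{j!}\int_{\Lambda_v^j}\rho(\mathbf z,z_1',\dots,z_j')\ \prod_lf_a(z_l')\ dz_1'\cdots dz_j'.$$
Since $K$ is positive semidefinite and bounded on $\Lambda_v$, Hadamard's inequality gives $\rho(z_1,\dots,z_k)\le A^k$ for some constant $A$. So the series converges absolutely. Differentiating termwise in $a$ shows that $F$ satisfies (22) with no error term.

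Let $t\to\infty$ along any sequence, and put
$$\delta(\mathbf z;a)=\limsup|F_t(\mathbf z;a)-F(\mathbf z;a)|.$$
After increasing $A$ we have $\delta(\mathbf z;a)\le A^{k+1}$.

Take first $g\equiv1$. Then $\delta(\mathbf z;-\infty)=0$ by (14), so Lemma 5 and Fatou's lemma give
$$\delta(\mathbf z;b)\le\int_{V(z)\le b}\delta(\mathbf z,z;V(z))\,dz.$$
After $j$ iterations the integral is over $j$ points of $\Lambda_v$ with ordered velocities. Hence
$$\delta(\mathbf z;b)\le A^{k+j+1}\,|\Lambda_v|^j/j!,$$
and letting $j\to\infty$ gives $\delta=0$.

For general $g$, neither $F_t(\mathbf z;-v)$ nor $F(\mathbf z;-v)$ depends on $g$. So $\delta(\mathbf z;-v)=0$ by the case just treated, and
$$\delta(\mathbf z;a)\le\int_{a<V(z)\le-v}\delta(\mathbf z,z;V(z))\,dz.$$
The same iteration gives $\delta=0$. In particular $F_t(\emptyset;-\infty)\to F(\emptyset;-\infty)$, which is the Fredholm series of the right side of (1). This completes the proof of the theorem.
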